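\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{defin}[equation]{Definition}
\newtheorem{conj}[equation]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\eps}{\varepsilon}
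\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Pet}{Pet}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\title[Central trivial zeros for Hermitian modular forms]{Central trivial zeros of the $p$-adic $L$-function of a Hermitian modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove the exceptional zero formula at the centre for ordinary cusp forms of canonical weight on $\mathrm U(m,m)$ whose Galois representation is irreducible over the cyclotomic tower. The rank, the CM field, the prime $p$ and the number of vanishing Euler factors are arbitrary. Over an imaginary quadratic field in which $p$ splits, the formula holds in both the cyclotomic and the anticyclotomic variables.

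\tableofcontents

\section{Introduction}

Let $K$ be a number field and $V$ the $p$-adic realization, with coefficients in a finite extension $E$ of $\Q_p$, of a motive over $K$ which is pure of weight $-1$. The centre of $L(V,s)$ is then $s=0$. Assume that $V$ is ordinary, with distinct Hodge--Tate weights, at every $v\mid p$, and let $\Gamma\cong\Z_p^r$ be the Galois group of an extension of $K$. One expects \cite{Co} an element $L_p\in\Oo_E[[\Gamma]][1/p]$ whose value at a finite order character $\chi$ is
\[
\prod_{v\mid p}\Ee_v(\chi)\cdot\frac{L^{(p)}(V\otimes\chi,0)}{\Omega},
\]
where $\Omega$ is a period and the $\Ee_v$ are modified Euler factors.

The factor $\Ee_v(1)$ vanishes exactly when two consecutive steps of the ordinary filtration at $v$ form an extension of $E$ by $E(1)$. Such a place is called \emph{exceptional}. The class of the extension spans a line in $H^1(K_v,E(1))=\widehat{K_v^\times}\otimes E$, and we write $q_v$ for the element of valuation $1$ on this line. Let $\mathcal I$ be the augmentation ideal, so that $\mathcal I^e/\mathcal I^{e+1}=\Sym^e(\Gamma\otimes E)$, and let $\rec_v$ be the reciprocity map.

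\begin{conj}\label{Conj}
Let $\Sigma$ be the set of exceptional places and $e=\#\Sigma$. Then $L_p\in\mathcal I^e$ and
\[
L_p\equiv\prod_{v\in\Sigma}\rec_v(q_v)\cdot\Ee^*\cdot\frac{L^{(p)}(V,0)}{\Omega}\mod\mathcal I^{e+1},
\]
where $\Ee^*$ is $\prod_v\Ee_v(1)$ with the vanishing factors removed.
\end{conj}

For the cyclotomic $\Z_p$-extension this is the conjecture of Mazur--Tate--Teitelbaum \cite{MTT} and Greenberg \cite{Gr}, written with the Fontaine--Mazur $\mathcal L$-invariants $\log_p\Nm_{K_v/\Q_p}(q_v)$. For elliptic curves and other $\Gamma$ it is part of the conjectures of Bertolini--Darmon \cite{BD96} and Disegni \cite{Di}.

In rank two, the cyclotomic formula is due to Greenberg--Stevens \cite{GS} over $\Q$, and to Mok \cite{Mok09}, Spie\ss{} \cite{Sp} and Barrera--Dimitrov--Jorza \cite{BDJ} over totally real fields. Anticyclotomic and two-variable formulas are proved in \cite{BD99,Di}. In higher rank there are formulas for simple, non-central zeros of Siegel forms \cite{Ro,LR} and of $\GL_3$ \cite{BGW}, and results on triple products of elliptic curves \cite{HY}.

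We treat here conjugate self-dual motives of any even rank over a CM field $K$, with maximal totally real subfield $F$. Let $\pi$ be a cuspidal automorphic representation of the quasi-split group $\mathrm U(m,m)$ attached to $K/F$. We assume throughout that
\begin{itemize}
\item $\pi_\infty$ is the holomorphic discrete series with the infinitesimal character of the trivial representation;
\item the base change $\Pi$ of $\pi$ to $\GL_{2m}(\A_K)$ is cuspidal;
\item $\pi$ is ordinary at $p$ (Definition \ref{DefOrd}).
\end{itemize}
Let $V$ be the Galois representation with $L(V,s)=L(\Pi,s+\frac12)$. For $v\mid p$, the first $m$ graded pieces of $V|_{G_{K_v}}$ are $\theta_{i,v}\eps^{m+1-i}$, where $\eps$ is the cyclotomic character and the $\theta_{i,v}$ are smooth. In terms of Tate's $\gamma$-factors we put
\begin{equation}\label{Euler}
\Ee_v(\chi,s)=\prod_{i=1}^m\gamma(s+m+1-i,\theta_{i,v}\chi_v,\psi_v)^{-1},\qquad\Ee_v(\chi)=\Ee_v(\chi,0).
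\end{equation}
Fix any Hecke character $\chi_0$ of $K$ of finite order. Let $S$ be a non-empty finite set of primes of $F$, prime to $p$, such that $K/\Q$, $\pi$ and $\chi_0$ are unramified outside $S$ and $p$. The $p$-adic $L$-function of $V\otimes\chi_0$ is the following.

\begin{theo}\label{ThmA}
There are $\Omega\in\C^\times$ and $L_p\in\Oo_E[[\Gamma]][1/p]$ such that, for every character $\chi'$ of $\Gamma$ of finite order and $\chi=\chi_0\chi'$,
\[
L_p(\chi')=\prod_{v\mid p}\Ee_v(\chi)\cdot\frac{L^{(Sp)}(V\otimes\chi,0)}{\Omega}.
\]
\end{theo}

When the primes of $F$ above $p$ split in $K$, such functions were constructed by Eischen--Harris--Li--Skinner \cite{EHLS}; see also Disegni--Liu \cite{DL}. We give a proof, valid for every $p$, because we need to modify the construction.

The exceptional places of $V\otimes\chi_0$ are those with $\theta_{m,v}\chi_{0,v}=1$. We call their set $\Sigma$, put $e=\#\Sigma$, and define
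\[
\Ee^*=\lim_{s\to0}\ \prod_{v\mid p}\Ee_v(\chi_0,s)\prod_{v\in\Sigma}(1-\Nm v^{\,s})^{-1}.
\]
This is finite and non-zero, since the $\theta_{i,v}$ take values in $p$-adic units. Our main result is:

\begin{theo}\label{ThmB}
Suppose that
\begin{enumerate}
\item[(a)] $V$ is absolutely irreducible over $K(\mu_{p^\infty})$;
\item[(b)] $\Gamma$ surjects onto the Galois group of the cyclotomic $\Z_p$-extension, and the images in $\Gamma$ of $\A_F^\times$ and of each $\Oo_{K_v}^\times$, $v\in\Sigma$, have rank one.
\end{enumerate}
Then Conjecture \ref{Conj} holds for $V\otimes\chi_0$. That is, $L_p\in\mathcal I^e$ and
\[
L_p\equiv\prod_{v\in\Sigma}\rec_v(q_v)\cdot\Ee^*\cdot\frac{L^{(Sp)}(V\otimes\chi_0,0)}{\Omega}\mod\mathcal I^{e+1}.
\]
\end{theo}

By purity the Euler factors at $S$ have neither zero nor pole at the centre, so nothing is lost by removing them. Condition (a) is automatic if $\Pi$ is a twist of the Steinberg representation at one finite place. Condition (b) always holds for the cyclotomic $\Z_p$-extension, where the theorem reads
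\[
\lim_{s\to0}\frac{L_p(\langle\eps\rangle^s)}{s^e}=\prod_{v\in\Sigma}\log_p\Nm_{K_v/\Q_p}(q_v)\cdot\Ee^*\cdot\frac{L^{(Sp)}(V\otimes\chi_0,0)}{\Omega}.
\]
If $K_v=\Q_p$ for all $v\in\Sigma$, then (b) also holds for the compositum of the cyclotomic and all anticyclotomic $\Z_p$-extensions. To our knowledge the formula was not known for these $p$-adic $L$-functions for any $m\ge2$.

As in \cite{GS}, we let the weight vary and divide out the vanishing Euler factor along a hyperplane, which gives an \emph{improved} $p$-adic $L$-function. Within the doubling method this is done by relaxing a support condition on the Fourier coefficients of the Eisenstein series, a technique of Rosso \cite{Ro}. The idea of improving at only some of the exceptional places comes from \cite{BDJ}.

The other ingredient of \cite{GS}, vanishing along the central line, is not available in general: a split prime with two exceptional places gives a double zero and no change of sign. We use instead three different improvements at each prime. Their Fourier coefficients differ by a factor $1$, a character of $\det\beta$, or $\ord\det\beta$. Together they determine a leading term of degree $k$ on $k+1$ hyperplanes, and therefore everywhere.

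The theorem does not assert that the $\mathcal L$-invariants are non-zero, and when the central value vanishes it only gives $L_p\in\mathcal I^{e+1}$. For odd symmetric powers of elliptic curves the non-vanishing of the $\mathcal L$-invariant is known, and we obtain exact orders in Section \ref{Examples}. We use Mok's endoscopic classification \cite{Mok15} as published; like Arthur's, it rests on the stabilization of the twisted trace formula.

\section{Notation on Hermitian forms}\label{Notation}

We fix an isomorphism $\C\cong\overline\Q_p$ and a CM type of $K$. We shall enlarge $E$ finitely many times without comment. Uniformizers correspond to geometric Frobenius elements. Let $\eta$ be the quadratic character of $K/F$ and $\psi$ the character of $\A_F/F$ with $\psi_\infty(x)=e^{2\pi i\Tr x}$. For a place $v$ of $K$ above $\pp$, put $\psi_v=\psi_\pp^{-1}\circ\Tr_{K_v/F_\pp}$.

We write $K_\pp=K\otimes_FF_\pp$, with ring of integers $\Oo_\pp$ and absolute value $|x|=|x\bar x|_\pp$. If $\chi$ is a character of $K_\pp^\times$ or $\A_K^\times$, then $\chi^c(x)=\chi(\bar x)$, and $\chi_F$ is the restriction of $\chi$ to $F_\pp^\times$ or $\A_F^\times$.

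Put $g^*={}^t\bar g$ and $\sw=\mat0{-1}10$. Let $\mathrm U(r,r)$ be the group of $g\in\GL_{2r}$ with $g\sw g^*=\sw$. Its Siegel parabolic is generated by the elements
\[
\bfm(a)=\mat a00{a^{*-1}}\quad(a\in\GL_r),\qquad\bfn(b)=\mat1b01\quad(b\in\Her_r).
\]
We write $\Her_r(\Oo_\pp)^\vee$ for the lattice dual to $\Her_r(\Oo_\pp)$ under $\psi(\tr\beta b)$. Set $G=\mathrm U(m,m)$ and $H=\mathrm U(2m,2m)$. On both groups we use the factor of automorphy
\[
j(g,Z)=\det(g)^{-m}\det(cZ+d)^{2m},\qquad g=\mat abcd,
\]
multiplied over the infinite places. For $G$ it is the inverse of the Jacobian of $Z\mapsto gZ$.

By a \emph{form} we mean an automorphic form $\varphi$ on $G(\A_F)$ such that $j(g_\infty,i)\varphi(g_\infty g_f)$ is a holomorphic function of $Z=g_\infty i$. For finite adelic $a$ it has an expansion
\[
j(g_\infty,i)\,\varphi(g_\infty\bfm(a))=|\det a|^m\sum_{\beta\ge0}c(\beta,a;\varphi)\,e^{2\pi i\Tr\tr\beta Z}.
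\]
By strong approximation and Hilbert's Theorem 90, the coefficients $c(\beta,a;\varphi)$ determine $\varphi$.

Let $T$ be the torus of the $\bfm(t)$ with $t=\diag(t_1,\dots,t_m)$; we identify $\bfm(t)$ with $t$. Let $N$ be the group of the $\bfm(u)\bfn(b)$ with $u$ upper unipotent, and $\delta$ the modulus character of $TN$, so that $\delta^{1/2}(t)=\prod_i|t_i|^{m-i+1/2}$. At a finite prime, or at all primes above $p$ together, let $T_0$ and $N_0$ be the groups of integral points and $T^+=\{t:tN_0t^{-1}\subset N_0\}$. The monoid $T^+$ generates $T$, and it acts on $N_0$-invariant vectors by
\[
U_t=\sum_{x\in N_0/tN_0t^{-1}}xt .
\]
Take representatives $x=\bfm(u)\bfn(b)$ and sum over $b$ first. We find that $c(\beta,a;U_t\varphi)$ is $\sum_uc(\beta,aut;\varphi)$ if $a^*\beta a$ lies in the dual lattice at the primes concerned, and is zero otherwise. In the same way, the standard Hecke operators at a split place $v\nmid p$ act on the coefficients by universal $\Z[1/\Nm v]$-linear formulas.

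\begin{defin}\label{DefOrd}
An automorphic representation $\sigma$ of $G(\A_F)$ is ordinary if $\sigma_p$ embeds in the normalized induction $\Ind(\theta\delta^{1/2})$, for a smooth character $\theta=(\theta_{i,v})$ of $T(F\otimes\Q_p)$ with values in $p$-adic units.
\end{defin}

We shall use the following known facts.

\begin{theo}\label{Galois}
Let $\sigma$ be an automorphic representation of $G(\A_F)$ with the infinitesimal character of the trivial representation.
\begin{enumerate}
\item There is a semisimple $2m$-dimensional representation $V_\sigma$ of $G_K$ with $V_\sigma^c\cong V_\sigma^\vee(1)$. Away from $p$ it is unramified wherever $\sigma$ and $K/\Q$ are, and there $L(V_\sigma,s)$ and $L(\sigma,s+\frac12)$ have the same Euler factors.
\item $V_\sigma$ is reducible if $\sigma$ is a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup, or if $\sigma$ is cuspidal with non-cuspidal base change.
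\item If $\sigma$ and its base change are cuspidal, the Weil--Deligne representation of $V_\sigma$ at every finite place is pure of weight $-1$. If moreover $\sigma$ is ordinary and $v\mid p$, then $V_\sigma|_{G_{K_v}}$ is upper triangular with diagonal characters $\alpha_{1,v},\dots,\alpha_{2m,v}$, where for $1\le i\le m$
\begin{equation}\label{alphas}
\alpha_{i,v}=\theta_{i,v}\,\eps^{m+1-i},\qquad\alpha_{2m+1-i,v}(y)=\theta_{i,\bar v}(\bar y)^{-1}\eps(y)^{i-m}.
\end{equation}
\end{enumerate}
\end{theo}

Parts (1) and (2) follow from \cite{La}, \cite{Mok15} and \cite{HLTT}. Purity is proved in \cite{Ca}. The last assertion is \cite[Theorem 2.4, Lemma 2.5]{Th15}, combined with the compatibility of local base change with parabolic induction \cite{BHN}.

\begin{lemma}\label{Exc}
Let $v\in\Sigma$. Then $\alpha_{m+1,v}\chi_{0,v}=1$, and the extension of $\alpha_{m+1,v}$ by $\alpha_{m,v}$ in $V$ has a Kummer class of non-zero valuation. In particular $q_v$ is defined. If $\bar v$ also lies in $\Sigma$, then $\chi_0\chi_0^c$ is trivial at $v$ and $q_{\bar v}=\bar q_v$.
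\end{lemma}

\begin{proof}
The character $\alpha_{m,v}\chi_{0,v}=\eps$ has Frobenius weight $-2$. By purity, it is the image under the monodromy operator of a copy of the trivial character. The $\alpha_{i,v}$ have distinct slopes, so this copy is $\alpha_{m+1,v}\chi_{0,v}$. The extension is therefore not crystalline, which means that its class has non-zero valuation. The last assertion follows from \eqref{alphas} and $V^c\cong V^\vee(1)$.
\end{proof}

\section{Eisenstein series}

This section introduces the Eisenstein series on $H$ that we shall interpolate, and computes their pairing with $\pi$. We prescribe local sections through their Fourier coefficients. The sections $f^+$ below are an adelic version of the twisting of B\"ocherer--Schmidt \cite{BS}, of the kind used in \cite{Liu,EHLS,DL}. We need two further kinds, $f^-$ and $f^\sharp$.

\subsection{Some local sections}

Let $\pp$ be a finite prime of $F$ and $\chi$ a unitary character of $K_\pp^\times$. Let $I(s,\chi)$ be the space of smooth functions on $H(F_\pp)$ with
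\[
f(\bfn(X)\bfm(A)h)=\chi^c(\det A)|\det A|^{s+m}f(h).
\]
For non-singular $\beta\in\Her_{2m}(F_\pp)$ put
\[
W_f(\beta)=\int f(\sw\bfn(X))\psi(-\tr\beta X)\,dX .
\]
The integral over a lattice is independent of the lattice once this is large, and it defines an entire function of $s$ \cite{Ka}. A change of variables gives
\begin{equation}\label{Waction}
\begin{aligned}
W_{\bfn(X)f}(\beta)&=\psi(\tr\beta X)W_f(\beta),\\
W_{\bfm(A)f}(\beta)&=\chi(\det A)^{-1}|\det A|^{m-s}W_f(A^*\beta A).
\end{aligned}
\end{equation}

Put $\chi^+=\chi$, $\chi^-=(\chi^c)^{-1}$ and
\[
\Delta_s(\beta)=(\chi_F\eta)\big((-1)^m\det\beta\big)\,|\det\beta|_\pp^{2s}.
\]
Let $M:I(-s,\chi^-)\to I(s,\chi)$ be the standard intertwining operator. Since $2m$ is even, the functional equation of Kudla--Sweet \cite[\S3, and p.~303 for split $\pp$]{KS} takes the form
\begin{equation}\label{KSeq}
W_{Mf}(\beta)=\varkappa(s)\Delta_s(\beta)W_f(\beta),
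\end{equation}
where $\varkappa$ is a non-zero meromorphic function which does not depend on $\beta$.

\begin{lemma}\label{Inj}
If $\mathrm{Re}(s)=0$, a section $f\in I(s,\chi)$ is determined by $W_f$. A meromorphic family $f_s$ for which all the $W_{f_s}(\beta)$ are holomorphic has no pole on $\mathrm{Re}(s)=0$.
\end{lemma}

\begin{proof}
On this line the induction is unitary, so $X\mapsto f(\sw\bfn(X))$ is square integrable. Its Fourier transform equals $W_f$ almost everywhere, and the big cell is dense. This proves the first claim. For the second, apply the first to the leading Laurent coefficient at a pole.
\end{proof}

Let $D=(K_\pp^\times)^{m-1}\times K_\pp$, viewed as a set of diagonal matrices, and let $\phi\in C_c^\infty(D)$. Define $\tilde\phi$ on $M_m(K_\pp)$ as follows. If $z=\bar u\,d\,u$, with $d\in D$ and with $\bar u$ and $u$ \emph{integral} lower and upper unipotent matrices, then $\tilde\phi(z)=\phi(d)$. Otherwise $\tilde\phi(z)=0$. Since $(\bar u,d,u)\mapsto\bar udu$ is an open embedding, $\tilde\phi$ is a Schwartz function. Put
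\[
\Phi_\phi\mat{\beta_1}{z^*}z{\beta_2}=
\begin{cases}\tilde\phi(z)&\text{if }\beta_1,\beta_2\in\Her_m(\Oo_\pp)^\vee,\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{Sections}
There are families $f^\pm_\phi\in I(s,\chi)$, holomorphic on $\mathrm{Re}(s)=0$, with
\[
W_{f^+_\phi}=\Phi_\phi,\qquad W_{f^-_\phi}=\Delta_s\Phi_\phi .
\]
If $\pp$ splits in $K$ and $\chi_F=1$, there is also $f^\sharp_\phi\in I(0,\chi)$ with
\[
W_{f^\sharp_\phi}(\beta)=\ord_\pp(\det\beta)\,\Phi_\phi(\beta).
\]
\end{lemma}

\begin{proof}
Take $f^+_\phi$ supported on the big cell, with $f^+_\phi(\sw\bfn(X))$ equal to the inverse Fourier transform of $\Phi_\phi$. To obtain $f^-_\phi$, apply $\varkappa(s)^{-1}M$ to the corresponding section of $I(-s,\chi^-)$. The result is holomorphic on the line by \eqref{KSeq} and Lemma \ref{Inj}. In the last case $\Delta_s(\beta)=\Nm\pp^{-2s\ord_\pp\det\beta}$. By the same lemma, $(f^-_\phi-f^+_\phi)/(\Nm\pp^{-2s}-1)$ is holomorphic at $s=0$, and we let $f^\sharp_\phi$ be its value there.
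\end{proof}

Let $\iota:G\times G\to H$ be the usual block embedding, compatible with $(Z_1,Z_2)\mapsto\diag(Z_1,Z_2)$. We let $G$ act on $I(s,\chi)$ through the first factor. For $t\in T(F_\pp)$ put
\[
(t\cdot_\pm\phi)(d)=\chi^\pm(\det t)^{-1}|\det t|^{\mp s}\phi(dt),\qquad o(t)=\ord_\pp(\det t\,\det\bar t).
\]

\begin{lemma}\label{Uaction}
Let $\mathrm{Re}(s)=0$. The sections of Lemma \ref{Sections} are fixed by $N_0$, and for $t\in T^+$
\[
U_tf^\pm_\phi=f^\pm_{t\cdot_\pm\phi},\qquad U_tf^\sharp_\phi=f^\sharp_{t\cdot_+\phi}+o(t)f^+_{t\cdot_+\phi}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Inj} we may compute with \eqref{Waction}. The invariance is then clear. Write the representatives in $U_t$ as $\bfm(u)\bfn(b)$. The sum over $b$ imposes $\beta_1\in\Her_m(\Oo_\pp)^\vee$ and gives a factor $|\det t|^{-m}$. By the uniqueness of the decomposition $z=\bar udu$, the function $\sum_u\tilde\phi(zut)$ is the one attached to $d\mapsto\phi(dt)$. This proves the formula for $f^+$. The other two follow, because replacing $\beta$ by $A^*\beta A$, with $A=\diag(ut,1)$, multiplies $\Delta_s$ by $\chi\chi^c(\det t)|\det t|^{2s}$ and adds $o(t)$ to $\ord_\pp\det\beta$.
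\end{proof}

We now pass to the localization of $I(s,\chi)^{N_0}$ in which all the $U_t$ are inverted. There $U_t$ is defined for every $t\in T(F_\pp)$. Writing $t$ as a quotient of two elements of $T^+$, we see that Lemma \ref{Uaction} holds for all $t$.

Fix a smooth character $\omega$ of $T_0$ and a sign $\pm$, and consider the character $\omega(d)\chi^\pm(\det d)$ of $T_0$. Let $B$ be a set of places $v$ of $K$ above $\pp$ such that this character does not depend on the coordinates $d_{m,v}$, $v\in B$. Extend it to a function on $D$ by letting these coordinates range over $\Oo_{K_v}$ instead of $\Oo_{K_v}^\times$, and by zero elsewhere. We write $f^\pm_B$ for the corresponding section. We define $f^\sharp_B$ from the same function as $f^+_B$. The group $T_0$ acts on all these sections through $\omega$.

\begin{prop}\label{Relations}
For $v\mid\pp$ let $y_v^\pm=\chi^\pm(\varpi_v)^{-1}U_{\diag(1,\dots,1,\varpi_v)}^{-1}$. Let $v\notin B$ and $B'=B\cup\{v\}$. The following identities hold in the localization whenever their terms are defined:
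\begin{enumerate}
\item $f^\pm_B=(1-\Nm v^{\pm s}y^\pm_v)f^\pm_{B'}$;
\item $f^+_\emptyset=f^-_\emptyset$ and $f^\sharp_\emptyset=0$;
\item $f^\sharp_B=(1-y^+_v)f^\sharp_{B'}-y^+_vf^+_{B'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Identities (1) and (3) follow from Lemma \ref{Uaction} for $t=\diag(1,\dots,1,\varpi_v^{-1})$, together with $\mathbf 1_{\Oo_{K_v}^\times}=\mathbf 1_{\Oo_{K_v}}-\mathbf 1_{\varpi_v\Oo_{K_v}}$. In (3) the prime is split, so $o(t)=-1$.

For (2) we use, as in \cite{BS}, that a high power of $U_p$ makes the diagonal blocks negligible. Apply $U_t$ with $t=\varpi_\pp^k1_m$. On the support of the result, $z\in\varpi_\pp^{-k}\GL_m(\Oo_\pp)$, while $\beta_1$ and $\beta_2$ stay in a fixed lattice. Moreover
\begin{equation}\label{Det}
(-1)^m\det\beta=\det z\,\det\bar z\,\det(1-z^{*-1}\beta_1z^{-1}\beta_2).
\end{equation}
For large $k$ this gives $\Delta_s(\beta)=\chi\chi^c(\det z)|\det t|^{-2s}$ and $\ord_\pp\det\beta=-o(t)$. By Lemmas \ref{Uaction} and \ref{Inj}, $U_tf^-_\emptyset=U_tf^+_\emptyset$ and $U_tf^\sharp_\emptyset=0$.
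\end{proof}

\subsection{Some Eisenstein series}

Let $\chi=\chi_0\chi'$, with $\chi'$ a finite order character of $\Gamma$. Note that $\chi'$ is unramified outside $p$. Fix a prime $\fl\notin S$ of $F$ which is prime to $p$ and split in $K$. Let $Q$ be either the set of primes above $p$, or this set together with $\fl$. We choose a global section $f$ as follows.
\begin{itemize}
\item At infinity we take $j(h,i)^{-1}|\det(ci+d)|^{-2s}$, with the usual absolute value.
\item At the primes outside $S\cup Q$ we take the spherical section.
\item Put $\sw_0=\sw\,\bfn\mat0{1_m}{1_m}0$ and let $P$ be the Siegel parabolic of $H$. At a prime of $S$ we take the section supported on $P\sw_0\mathcal K$ and equal to $1$ on $\sw_0\mathcal K$. Here $\mathcal K$ is a small principal congruence subgroup, independent of $\chi'$.
\item At $\pp\in Q$ we take any section of Lemma \ref{Sections}, with one restriction. At one prime of $Q$, which is $\fl$ if $\fl\in Q$, the section must be $f^+_\phi$ with $\phi$ supported on $\varpi_\pp^{-k}T_0$. We fix $k$ so large that, by \eqref{Det}, $\Phi_\phi$ is supported on non-singular matrices. At $\fl$ we always take for $\phi$ the characteristic function of this set.
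\end{itemize}
Define
\[
\Eis(h,s)=\prod_{i=1}^{2m}L^{(S\cup Q)}(2s+i,\chi_F\eta^i)\sum_{\gamma\in P(F)\backslash H(F)}f(\gamma h).
\]
The sum has no pole on the unitary axis $\mathrm{Re}(s)=0$. Neither has the product, because $\chi_F\eta$ is totally odd. So $\Eis$ is equivariant in $f$ on this axis, and in particular $\Eis(\cdot,0)$ is holomorphic of weight $j$.

For a pair $(\beta_0,a_0)$, to be chosen below, we take a Fourier coefficient in the second variable:
\[
\Ff(f,s)(g)=\chi(\det\bfm(a_0))\int\Eis\big(\iota(g,\bfn(b)\bfm(a_0)),s\big)\,\psi(-\tr\beta_0b)\,db,
\]
the integral being over $\Her_m(F)\backslash\Her_m(\A_F)$. Then $\Ff(f,0)$ is a form, and its level away from $p$ can be taken neat and independent of $\chi'$.

\begin{prop}\label{Fourier}
Up to a non-zero constant, independent of $\chi'$ and of the sections at $p$, we have
\[
c(\beta_1,a;\Ff(f,0))=\chi(\det\bfm(a_0))\,\chi(\det A)^{-1}\sum_\beta\prod_{\pp}W_\pp(A^*\beta A).
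\]
Here $A=\diag(a,a_0)$ and $\beta$ runs over the totally positive matrices $\mat{\beta_1}{z^*}z{\beta_0}$. The local factors are as follows.
\begin{itemize}
\item For $\pp\in Q$, $W_\pp$ is the function given by Lemma \ref{Sections}.
\item For $\pp\in S$, $W_\pp$ is an $\Oo_E$-valued Schwartz function independent of $\chi'$.
\item For the other primes, $W_\pp(\beta)$ is a polynomial in $\chi_F(\varpi_\pp)$ over $\Z[1/\Nm\pp]$. It is $0$ if $\beta$ is not integral and $1$ if $\beta$ is unimodular.
\end{itemize}
In particular the sum is finite.
\end{prop}

\begin{proof}
One local section is supported on the big cell. At points of $H(F_\infty)P(\A_{F,f})$, therefore, only that cell contributes, and every Fourier coefficient is a product of local integrals. The singular coefficients vanish by the choice of $k$. At $s=0$ the archimedean integral vanishes unless $\beta$ is totally positive. In that case it is a constant multiple of $j(h,i)^{-1}e^{2\pi i\Tr\tr\beta Z}$; no power of $\det\beta$ appears, since the weight equals the size of $\beta$. For this and for the spherical factors see \cite[\S\S13, 18]{Sh}. At $S$ the integral is the Fourier transform of the characteristic function of a coset of a lattice. Now apply \eqref{Waction} and restrict to $G\times G$.
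\end{proof}

\subsection{The integral formula}

For $\pp\in Q$, fix a non-zero linear form $\lambda_\pp$ on $\pi_\pp$ with
\[
\lambda_\pp(\pi(tx)y)=\theta\delta(t)\lambda_\pp(y)\qquad(t\in T,\ x\in N).
\]
Above $p$ it comes from Definition \ref{DefOrd}. At $\fl$ we choose any unramified $\theta$ with $\pi_\fl\subset\Ind(\theta\delta^{1/2})$, and we define $\Ee_v(\chi,s)$ for $v\mid\fl$ by \eqref{Euler}.

For an automorphic form $\Ff$ on $G$, put $\Pet(\Ff)=\int_{G(F)\backslash G(\A_F)}\Ff\varphi$. Here $\varphi\in\bar\pi\cong\pi^\vee$ is the following pure tensor. It is anti-holomorphic at infinity and spherical outside $S\cup Q$. At $S$ it is a fixed non-zero vector, and we take $\mathcal K$ small enough to fix it. At $\pp\in Q$ it is the average of $\lambda_\pp$ over a small open subgroup fixing $\Ff$.

The value $\Pet(\Ff)$ does not depend on the choice of this subgroup. The form $\Pet$ transforms under the spherical Hecke operators by the eigenvalues of $\pi$, and $\Pet\circ U_t=\theta(t)\Pet$.

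\begin{prop}\label{Integral}
For a suitable $(\beta_0,a_0)$ the following holds. If the sections at the primes of $Q$ are $f^+_{\phi_\pp}$, then
\begin{multline*}
\Pet(\Ff(f,s))=C(s)\,L^{(S\cup Q)}(V\otimes\chi,s)\prod_{v\mid Q}\Ee_v(\chi,s)\\
\times\prod_{\pp\in Q}\int_{T(F_\pp)}\phi_\pp(d)\,\theta(d)^{-1}\chi(\det d)^{-1}|\det d|^{-s}\,d^\times d,
\end{multline*}
in the sense of meromorphic continuation. The function $C(s)$ is independent of $\chi'$ and of the $\phi_\pp$, and it is finite and non-zero at $s=0$.
\end{prop}

\begin{proof}
Let $h\mapsto h^\flat$ be conjugation by $\mat0110$ on $G$. The open orbit of $G\times G$ on $P\backslash H$ is that of $\sw_0$, its stabilizer consists of the pairs $(h^\flat,h)$, and
\begin{equation}\label{Stab}
f(\sw_0\iota(h^\flat g,h))=\chi(\det h)^{-1}f(\sw_0\iota(g,1)).
\end{equation}
The doubling identity \cite[Part A]{GPR} thus reads
\[
\int\Eis(\iota(g,h),s)\varphi(g)\,dg=\chi(\det h)^{-1}\,(\mathcal Z\varphi)(h^\flat),
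\]
where $\mathcal Z$ is the normalizing factor of $\Eis$ times the product of the local operators $\mathcal Z_\pp=\int f_\pp(\sw_0\iota(g,1))\pi_\pp^\vee(g)\,dg$.

The spherical primes and the normalizing factor contribute $L^{(S\cup Q)}(\Pi\otimes\chi,s+\frac12)$ \cite{Li}. At a prime of $S$, the function $f_\pp(\sw_0\iota(g,1))$ is the characteristic function of a principal congruence subgroup, and we get a volume. At infinity the operator preserves the minimal type, which is a line. For $s=0$ its kernel is a constant multiple of $j(g,i)^{-1}\det(gi+i)^{-2m}$. This is the matrix coefficient of the lowest vector of the discrete series $\pi_\infty$, so the scalar is finite and non-zero by Schur orthogonality.

Now let $\pp\in Q$. As in \cite{Liu,EHLS,DL}, we reduce to a Godement--Jacquet integral. Write $g=\bfn(b')^\flat\,\bfm(x^{-1})\,\bfn(b)$, so that $dg=|\det x|^{-m}db'\,d^\times x\,db$. By \eqref{Stab}, $f^+_\phi(\sw_0\iota(g,1))$ vanishes unless $b$ and $b'$ are integral. In that case it is, up to a constant,
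\[
\chi(\det x)|\det x|^{s+m}\hat\phi(x),\qquad\hat\phi(x)=\int\tilde\phi(z)\psi(\Tr\tr zx)\,dz .
\]
Let $y\in\pi_\pp$, and let $y'$ be its average over the integral $\bfn(b')^\flat$. The function
\[
\mathsf c(x)=|\det x|^{-m/2}\lambda_\pp(\pi(\bfm(x))y')
\]
lies in the principal series of $\GL_m(K_\pp)$ induced from the characters $\theta_i|\cdot|^{m-i+1/2}$. Up to a constant,
\[
\langle y,\mathcal Z_\pp\varphi_\pp\rangle=\int_{\GL_m(K_\pp)}\hat\phi(x)\,\mathsf c(x)\,\chi(\det x)|\det x|^{s+m/2}\,d^\times x .
\]
This converges absolutely for $\mathrm{Re}(s)\gg0$, which justifies the replacement of the average of $\lambda_\pp$ by $\lambda_\pp$ itself.

Since $\hat\phi$ and $\tilde\phi$ are bi-invariant under an open subgroup, we may treat $\mathsf c$ as a matrix coefficient. By the functional equation of \cite[\S3]{GJ}, the integral equals
\[
\prod_{v\mid\pp}\Ee_v(\chi,s)\int\tilde\phi(z)\,\mathsf c(z^{-1})\,\chi(\det z)^{-1}|\det z|^{m/2-s}\,d^\times z .
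\]
Substitute $z=\bar udu$. The Jacobian is the modulus character $\delta'$ of the Borel subgroup of $\GL_m$, and
\[
\mathsf c(z^{-1})=\theta\delta'(d)^{-1}|\det d|^{-m/2}\,\mathsf c(\bar u^{-1}).
\]
We obtain the integral over $T(F_\pp)$ in the statement, times a constant multiple of
\[
\lambda^\natural_\pp(y)=\int_{N_0^\flat}\lambda_\pp(\pi(x)y)\,dx .
\]
The linear form $\lambda_\pp^\natural$ is smooth, because it is a multiple of $\mathcal Z_\pp\varphi_\pp$ for suitable $\phi$ and $s$. It does not depend on $\chi$, $\phi$ or $s$. It is non-zero, since for very dominant $t$ the value $\lambda^\natural_\pp(\pi(t)y)$ is a non-zero multiple of $\lambda_\pp(y)$.

Thus $\mathcal Z\varphi$ is the stated scalar times a fixed non-zero vector $\varphi^\natural\in\bar\pi$. The involution $\flat$ is anti-holomorphic on the symmetric space, so $h\mapsto\varphi^\natural(h^\flat)$ is a non-zero form. We take for $(\beta_0,a_0)$ the index of one of its non-zero coefficients.
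\end{proof}

\section{Families of Eisenstein series}

\subsection{Families of ordinary Hermitian forms}

We keep the weight fixed and let only the Nebentypus vary. Following Wiles \cite{Wi}, we work with formal $q$-expansions; no control theorem is needed.

For $v\in\Sigma\cup\overline\Sigma$, let $\W_v\cong\Z_p$ be the image of $\Oo_{K_v}^\times$ under $\log_p\circ\Nm_{K_v/\Q_p}$. Put $\W=\prod_v\W_v$. A character $\kappa$ of $\W$ defines a character
\[
\theta^\kappa(t)=\theta(t)\prod_v\kappa_v(t_{m,v})
\]
of $T_0$. For $\kappa$ of finite order, let $M(\kappa)$ be the space of $N_0$-invariant forms, of our fixed level away from $p$, on which $T_0$ acts through $\theta^\kappa$. It is the union of the finite-dimensional, Hecke stable spaces $M_k(\kappa)$ whose level at $p$ is the group $\mathcal K_k$ of integral elements congruent to the Borel subgroup modulo $p^k$.

Fix a strictly dominant $t_0\in T^+$ and put $U=U_{t_0}$. Let $M^{\mathrm{ord}}(\kappa)$ be the sum of the generalized eigenspaces of $U$ whose eigenvalues are $p$-adic units.

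\begin{lemma}\label{Bounded}
There is an integer $d_0$ with $\dim M^{\mathrm{ord}}(\kappa)\le d_0$ for all $\kappa$.
\end{lemma}

\begin{proof}
This is Hida's argument. Forms are holomorphic differentials of top degree, with logarithmic poles on a toroidal compactification. By Deligne's degeneration theorem, $M_k(\kappa)$ injects into the middle cohomology of level $\mathcal K_k$ with coefficients in the rank one local system attached to $\theta^\kappa$. The injection commutes with $U$, which preserves integral cohomology.

So it suffices to bound the ordinary part of the cohomology with coefficients reduced modulo the maximal ideal. This reduction does not depend on $\kappa$, which has $p$-power order. For $k\ge2$ the operator $U$ factors through level $\mathcal K_{k-1}$, so the ordinary part does not depend on $k$ either.
\end{proof}

Put $\Lambda=\Oo_E[[\Gamma\times\W]]$ and let $Y$ be a torsion-free quotient of $\Gamma\times\W$. A \emph{$Y$-adic form} is a collection of elements $c(\beta,a)\in\Oo_E[[Y]]$ whose value at each finite order character $x=(\chi',\kappa)$ of $Y$ is the collection of coefficients of a form in $M(\kappa)$. By Section \ref{Notation}, the $U_t$ and the Hecke operators at split places outside $S\cup Q$ act on $Y$-adic forms.

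The sequence $U^{k!}$ converges on each specialization. The ring $\Oo_E[[Y]]$ is compact and its finite order characters separate points, so the sequence also converges, coefficient by coefficient, on $Y$-adic forms. We call the limit $e_{\mathrm{ord}}$ and its image $\M_Y$. All the $U_t$ are invertible on $\M_Y$.

\begin{lemma}
The $\Lambda$-module $\M_Y$ is finitely generated.
\end{lemma}

\begin{proof}
Forms which are linearly independent over $\Oo_E[[Y]]$ have a non-zero minor of coefficients, so they remain independent at some $x$. There are thus at most $d_0$ of them. Take a maximal independent set, with non-zero minor $\mu$. By Cramer's rule, $\mu\M_Y$ lies in its span.
\end{proof}

\subsection{The Hecke algebra at $\pi$}

In this subsection we assume (a). Fix finitely many quotients $Y$. Let $\T$ be the $\Lambda$-algebra generated by the above Hecke operators acting on $\bigoplus_Y\M_Y$. It is commutative and finite over $\Lambda$.

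Let $R$ be the completion of $\Lambda[1/p]$ at the trivial character, and $\mm$ its maximal ideal. Using the coordinates $\log[\gamma]$, we identify $R$ with the completed symmetric algebra of $(\Gamma\times\W)\otimes E$. Let $\T_\pi$ be the local factor of $\T\otimes_\Lambda R$ attached to the eigenvalues of $\pi$ and to $\theta$, and let $1_\pi$ be its idempotent. If these eigenvalues do not occur, we put $\T_\pi=0$ and $1_\pi=0$.

For a continuous character $\xi$ with values in $R^\times$, write $d\xi=\xi/\xi(0)-1\bmod\mm^2$. This is an additive character with values in $\mm/\mm^2$. If $\xi$ is defined on $K_v^\times$, we extend $d\xi$ linearly to $\widehat{K_v^\times}\otimes E$.

\begin{prop}\label{Hecke}
There is a character $\vartheta:T(F\otimes\Q_p)\to R^\times$ which lifts $\theta$, restricts to the universal $\theta^\kappa$ on $T_0$, and has the following properties:
\begin{enumerate}
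\item $U_t=\vartheta(t)$ in $\T_\pi$;
\item $d\vartheta$ takes values in $\W\otimes E$;
\item $d\vartheta_{m,v}(q_v)+d\vartheta_{m,\bar v}(\bar q_v)=0$ for all $v\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $\T_\pi\ne0$.

\emph{A Galois representation over $\T_\pi$.} Let $M_x$ be the span of the specializations of $\M_Y$ at $x$. We call the systems of eigenvalues occurring in the spaces $M_x$ the classical points of $\T$. An element which vanishes at all of them has zero $d_0$-th power. By Theorem \ref{Galois}(1), compactness and Chebotarev's theorem, the traces of the $V_\sigma$ glue to a continuous pseudo-character $\tau:G_K\to\T_{\mathrm{red}}$.

Choose $g_i\in G_K$ whose images form a basis of $\mathrm{End}(V)$, and let $h\in\T$ lift $\det(\tau(g_ig_j))$. Then $h$ is a unit in $\T_\pi$, and $V_\sigma$ is irreducible at every classical point where $h\ne0$. By Theorem \ref{Galois}(2), the space $h^{d_0}M_x$ consists of cusp forms with cuspidal base change.

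The algebra $\T$ acts semisimply on this space. Indeed, ordinary vectors inject into the Jacquet module, and an ordinary exponent occurs there at most once, because its Weyl conjugates have different slopes. So an element of $\T$ which vanishes at all classical points with $h\neq0$ is killed by $h^{d_0}$, and is zero in $\T_\pi$.

In particular $\tau$ maps to $\T_\pi$. By \cite{Rq}, it is there the trace of a deformation $\rho$ of $V$, and $\rho^c\cong\rho^\vee(1)$.

\emph{The representation $\rho$ is ordinary.} We use the identities of \cite[\S6.2]{ACC}. For $v\mid p$, define characters $\tilde\alpha_i$ of $G_{K_v}$ with values in $\T^\times$ by \eqref{alphas}, with $t\mapsto U_t$ in place of $\theta$. By Theorem \ref{Galois}(3) and the previous step, in $\T_\pi$ we have $\tau=\sum_i\tilde\alpha_i$ on $G_{K_v}$ and
\[
\tau\Big(g\prod_{i=1}^{2m}\big(\gamma_i-\tilde\alpha_i(\gamma_i)\big)\Big)=0\qquad(g\in G_K,\ \gamma_i\in G_{K_v}).
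\]
The image of $\rho$ spans the matrix algebra, so $\prod_i(\rho(\gamma_i)-\tilde\alpha_i(\gamma_i))=0$.

Pick $\gamma$ at which the $\alpha_{i,v}$ take distinct values, and set $\gamma_i=\gamma$ for $i>1$. We find that $G_{K_v}$ acts through $\tilde\alpha_1$ on the first eigenline of $\rho(\gamma)$. Setting instead $\gamma_1=\gamma$, we find that the product over $i>1$ vanishes on the quotient by this line. By induction, $\rho|_{G_{K_v}}$ is upper triangular with diagonal $(\tilde\alpha_i)$.

\emph{Proof of (1) and (2).} Consider a tangent vector of $\T_\pi$ which kills $\W\otimes E$. It gives a polarized first order deformation of $V$, hence a class in $H^1(F,\ad V)$. At $v\mid p$ this deformation is ordinary, and its diagonal characters are constant on inertia. It is therefore potentially semistable \cite{PR}. By purity, $H^1_g=H^1_f$ for $\ad V$ at $p$, and $H^1=H^1_f$ at the other primes. So the class lies in $H^1_f(F,\ad V)$.

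Thorne \cite[Theorem A]{Th22} proves that this group vanishes for every polarizable, regular algebraic, cuspidal $\Pi$ whose Galois representation is irreducible over $K(\mu_{p^\infty})$. Hence the deformation is trivial. Its traces are then constant, and so are the $\tilde\alpha_i$, which are residually distinct.

It follows that, in the cotangent space of $\T_\pi$, all Hecke operators lie in the image of $\W\otimes E$. Therefore $R\to\T_\pi$ is surjective, and we can lift $t\mapsto U_t$ to a character $\vartheta$ satisfying (1) and (2).

\emph{Proof of (3).} This is the computation of \cite{GS}. For any tangent vector of $\T_\pi$, the two middle steps of $\rho|_{G_{K_v}}$ lift the class $q_v$ to $H^1(K_v,\tilde\alpha_m/\tilde\alpha_{m+1})$. The obstruction to such a lift is the cup product of $q_v$ with the derivative of $\tilde\alpha_m/\tilde\alpha_{m+1}$. By local reciprocity and \eqref{alphas}, this obstruction is, up to sign, the left side of (3) evaluated on the tangent vector.

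So the left side of (3) is the linear term of an element of $\mathfrak a=\ker(R\to\T_\pi)$. Since $q_v$ has valuation $1$, we can make it vanish by multiplying $\vartheta_{m,v}$ by an unramified character with values in $1+\mathfrak a$. This preserves (1) and (2). By Lemma \ref{Exc} there is only one condition for each prime of $F$, so these corrections do not interfere with one another.

If $\T_\pi=0$, condition (1) is empty. We take any $\vartheta$ satisfying (2) and make the same correction.
\end{proof}

\subsection{The Eisenstein families}

In this subsection $\fl\in Q$. For $v\in\Sigma$ and $y\in K_v^\times$, put
\begin{equation}\label{xi}
\xi_v^+(y)=\vartheta_{m,v}(y)\chi_v(y),\qquad\xi^-_v(y)=\vartheta_{m,\bar v}(\bar y)\chi_v(y)^{-1},
\end{equation}
where $\chi$ is $\chi_0$ times the universal character of $\Gamma$. Both characters are trivial modulo $\mm$, by Lemma \ref{Exc}. Their restrictions to $\Oo_{K_v}^\times$ are homomorphisms to $\Gamma\times\W$ which do not depend on the choice of $\vartheta$.

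Let $\nu$ assign a symbol $+$, $-$ or $\sharp$ to each prime of $F$ above $p$. We require $\nu_\pp=+$ if no place of $\Sigma$ lies above $\pp$. We allow $\nu_\pp=\sharp$ only if two places of $\Sigma$ lie above $\pp$. For $v\mid\pp$ we write $\xi_v^\nu$ for $\xi_v^-$ if $\nu_\pp=-$, and for $\xi_v^+$ otherwise.

For $J\subset\Sigma$, let $Y(\nu,J)$ be the largest torsion-free quotient of $\Gamma\times\W$ in which $\xi_v^\nu(\Oo_{K_v}^\times)$ is trivial for all $v\in J$. Let $Y^0(\nu,J)$ be its largest torsion-free quotient in which the image of $\A_F^\times$ is trivial as well. These are the quotients that we use to define $\T$.

Let $x=(\chi',\kappa)$ be a finite order character of $Y(\nu,J)$, or of $Y^0(\nu,J)$ if the symbol $\sharp$ occurs. At $\pp\mid p$ we take $\omega=\theta^\kappa$ and the section
\[
f^+_{J_\pp},\qquad f^-_{\overline{J_\pp}}\qquad\text{or}\qquad f^\sharp_{J_\pp},
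\]
according to $\nu_\pp$. Here $J_\pp$ is the set of places of $J$ above $\pp$. The conditions on $x$, together with Lemma \ref{Exc} in the third case, ensure that these sections are defined.

\begin{prop}\label{Family}
Up to a fixed constant, the forms $\Ff(f,0)$ are the specializations of a $Y(\nu,J)$-adic form $\Ff_{\nu,J}$. If $\sharp$ occurs, the same holds with $Y^0(\nu,J)$ in place of $Y(\nu,J)$.
\end{prop}

\begin{proof}
Each $\Ff(f,0)$ lies in $M(\kappa)$. By Proposition \ref{Fourier} and Lemma \ref{Sections}, each of its coefficients is a finite sum $\sum_ia_i\,x(\gamma_i)$, where $a_i\in\Oo_E$ and $\gamma_i\in\Gamma\times\W$ do not depend on $x$.
\end{proof}

We absorb the constant into $\Ff$ from now on.

\section{$p$-adic $L$-functions}

The space $M^{\mathrm{ord}}(1)$ is finite-dimensional. On it, $\Pet$ is therefore an $E$-linear combination of finitely many Fourier coefficients. We use the same combination to define $\Pet:\M_Y\to\Oo_E[[Y]][1/p]$ for every $Y$. On $M(1)$ we have $\Pet\circ e_{\mathrm{ord}}=\Pet$, because $\theta(t_0)$ is a unit.

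\begin{proof}[Proof of Theorem \ref{ThmA}]
Take $\fl\notin Q$ and $\kappa=1$. At $p$ take the sections $U_tf^+_\emptyset$, where $t$ is a fixed large power of $p$. As in Proposition \ref{Family}, we obtain a $\Gamma$-adic form. Let $L_p$ be its image under $\Pet\circ e_{\mathrm{ord}}$. The product of the integrals in Proposition \ref{Integral} is $\theta(t)\,\mathrm{vol}(T_0)$, which does not depend on $\chi'$. The interpolation formula follows.
\end{proof}

From now on we assume (a) and (b), and we take $\fl\in Q$. Let $R_{\nu,J}$ and $R^0_{\nu,J}$ be the quotients of $R$ attached to $Y(\nu,J)$ and $Y^0(\nu,J)$. Let $n(\nu,J)$ be the number of places of $J$ lying above primes with symbol $-$. We define the \emph{improved $p$-adic $L$-functions}
\[
\bL_{\nu,J}=(-1)^{n(\nu,J)}\Pet(1_\pi e_{\mathrm{ord}}\Ff_{\nu,J}).
\]
They lie in $R_{\nu,J}$, or in $R^0_{\nu,J}$ if $\sharp$ occurs.

The identities of Proposition \ref{Relations} hold for $e_{\mathrm{ord}}\Ff(f,0)$ at each finite order character, so they hold for the ordinary projections of the families. By Proposition \ref{Hecke}(1) they pass to the functions $\bL_{\nu,J}$, with $U_t$ replaced by $\vartheta(t)$.

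\begin{theo}\label{Improved}
There is $\mathcal A\in\Oo_E[[\Gamma]][1/p]$, non-zero at the trivial character, such that the following holds. Put
\[
L^*=\mathcal A(1)\,\Ee^*\,\frac{L^{(Sp)}(V\otimes\chi_0,0)}{\Omega},
\]
and let $\nu$ take only the values $\pm$.
\begin{enumerate}
\item The restriction of $\bL_{\nu,\emptyset}$ to $\kappa=1$ is $\mathcal AL_p$.
\item If $J_\pp=\emptyset$, then $\bL_{\nu,J}$ does not depend on $\nu_\pp$.
\item If $v\in\Sigma\setminus J$ lies above $\pp$, then in $R_{\nu,J\cup\{v\}}$ we have
\[
\bL_{\nu,J}=\nu_\pp\big(1-\xi_v^\nu(\varpi_v)^{-1}\big)\bL_{\nu,J\cup\{v\}}.
\]
\item $\bL_{\nu,\Sigma}(0)=L^*$.
\end{enumerate}
\end{theo}

\begin{proof}
Parts (2) and (3) follow from parts (2) and (1) of Proposition \ref{Relations} at $s=0$.

At the points with $\kappa=1$, the form $\Pet$ is Hecke equivariant with the eigenvalues of $\pi$. So in computing the quantities in (1) and (4) we may omit $1_\pi$. By Proposition \ref{Integral}, part (1) holds with $\mathcal A(\chi')$ equal to a non-zero constant, times a monomial in the $\chi(\varpi_v)$ for $v\mid\fl$, times
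\[
\prod_{v\mid\fl}\Ee_v(\chi)\,L_v(V\otimes\chi,0)^{-1}.
\]
The $L$-factors in the numerator of $\Ee_v$ occur in $L_v$, so this product is a Laurent polynomial in the $\chi(\varpi_v)$. It does not vanish at $\chi_0$, because $\pi_\fl$ is tempered.

For (4), take $\chi=\chi_0$ and $\kappa=1$, and let $s$ vary on the imaginary axis. Let $Z_{\nu,J}(s)$ be the value of $\Pet(\Ff(f,s))$ for the sections attached to $(\nu,J)$. It is continuous at $s=0$. Under $\Pet$, the operators $y^\pm$ that occur act as $1$. So Proposition \ref{Relations} gives
\[
Z_{+,\emptyset}(s)=Z_{\nu,\emptyset}(s)=Z_{\nu,\Sigma}(s)\prod_{v\in\Sigma}(1-\Nm v^{\pm s}),
\]
with the signs prescribed by $\nu$. By Proposition \ref{Integral},
\[
\lim_{s\to0}Z_{+,\emptyset}(s)\prod_{v\in\Sigma}(1-\Nm v^{\,s})^{-1}=L^*.
\]
Since $(1-\Nm v^{\,s})/(1-\Nm v^{-s})$ tends to $-1$, we get $Z_{\nu,\Sigma}(0)=(-1)^{n(\nu,\Sigma)}L^*$.
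\end{proof}

\section{A formula for the leading term}

For $v\in\Sigma$ put $\ell_v=d\xi_v^+(q_v)$, which we view as a linear form in $R$. By Proposition \ref{Hecke}(3),
\begin{equation}\label{ell}
\ell_v=d\xi_v^+(q_v)=-d\xi_v^-(q_v).
\end{equation}
Recall that $q_v$ has valuation $1$. In any quotient of $R$ in which $\xi^\pm_v$ is unramified, we therefore have
\begin{equation}\label{ellcong}
\pm\big(1-\xi_v^\pm(\varpi_v)^{-1}\big)\equiv\ell_v\mod\mm^2 .
\end{equation}

We now describe the hyperplanes that we shall use. Let $u=1+2p$. Write $k_v$ for the image of $u\in\Oo_{K_v}^\times$ in $\W\otimes E$, and $z_v$ for its image in $\Gamma\otimes E$. By (b), the map $\Oo_{K_v}^\times\to\Gamma$ factors through $\W_v$ for $v\in\Sigma$. Hence $\xi_v^\pm$ is unramified exactly on the hyperplane $h_v^\pm=0$, where
\[
h^+_v=k_v+z_v,\qquad h^-_v=k_{\bar v}-z_v .
\]
So $R_{\nu,J}=R/(h_v^\nu:v\in J)$. By (b) again, $R^0_{\nu,J}=R_{\nu,J}/(h^0)$ for a non-zero $h^0\in\Gamma\otimes E$.

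For fixed $\nu$, the forms $h^\nu_v$ involve pairwise distinct variables $k$. Together with a basis of $\Gamma\otimes E$, they are therefore linearly independent.

\begin{theo}\label{Main}
Let $\nu$ take only the values $\pm$, let $J\subset\Sigma$, and put $k=\#(\Sigma\setminus J)$. Then in $R_{\nu,J}$
\[
\bL_{\nu,J}\equiv L^*\prod_{v\in\Sigma\setminus J}\ell_v\mod\mm^{k+1}.
\]
\end{theo}

\begin{proof}
We argue by induction on $k$, for all $\nu$ at once. The case $k=0$ is Theorem \ref{Improved}(4).

Let $k>0$. A homogeneous polynomial of degree at most $k$ which vanishes on $k+1$ distinct hyperplanes is zero. It is therefore enough to prove the congruence on $k+1$ distinct hyperplanes. For $v\notin J$ it holds on $h_v^\nu=0$, by Theorem \ref{Improved}(3), \eqref{ellcong} and the induction hypothesis. This gives $k$ hyperplanes. To find one more we distinguish two cases.

\emph{Case 1: some $v\in\Sigma$ lies above a prime $\pp$ with $J_\pp=\emptyset$.} Let $\nu'$ be obtained from $\nu$ by changing the sign at $\pp$. By Theorem \ref{Improved}(2), $\bL_{\nu,J}=\bL_{\nu',J}$. The argument just given shows that the congruence also holds on $h_v^{\nu'}=0$.

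This hyperplane is new. Indeed, $h_v^{\nu'}$ can share its variable $k$ only with $h^\nu_{\bar v}$, and only if $\bar v\in\Sigma$. In that case the two forms differ by $\pm(z_v+z_{\bar v})$, which is non-zero in the cyclotomic quotient of $\Gamma$. This includes the case $v=\bar v$.

\emph{Case 2: there is no such place.} Then the places $v_1,\dots,v_k$ of $\Sigma\setminus J$ lie above distinct split primes $\pp_1,\dots,\pp_k$, and each $\bar v_i$ belongs to $J$. We prove the congruence on the hyperplane $h^0=0$, that is, in $R^0_{\nu,J}$.

By Lemma \ref{Exc}, $\chi_F$ is trivial on $F_{\pp_i}^\times$ in this ring. So $\xi^-_{v_i}(y)=\xi^+_{\bar v_i}(\bar y)$, and \eqref{ell} gives
\begin{equation}\label{opposite}
\ell_{\bar v_i}=-\ell_{v_i}.
\end{equation}
Moreover $\Delta_0=1$ and $\chi^-=\chi^+$ at $\pp_i$, so $f^-_B=f^+_B$ there. Suppose that $\nu_{\pp_i}=-$. If we change this sign to $+$ and replace $\bar v_i$ by $v_i$ in $J$, the ring and the family are unchanged, and both sides of the congruence change sign. We may thus assume that $\nu_{\pp_i}=+$ for all $i$.

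Let $\nu^\sharp$ be obtained from $\nu$ by putting $\sharp$ at every $\pp_i$. Proposition \ref{Relations}(3) for $B=\emptyset$, together with $f^\sharp_\emptyset=0$, gives
\[
f^+_{\{\bar v_i\}}=\big((y^+_{\bar v_i})^{-1}-1\big)f^\sharp_{\{\bar v_i\}}.
\]
In $R^0_{\nu,J}$ we therefore have
\[
\bL_{\nu,J}=\bL_{\nu^\sharp,J}\prod_{i=1}^k\big(\xi^+_{\bar v_i}(\varpi_{\bar v_i})-1\big)\equiv\bL_{\nu^\sharp,J}(0)\prod_{i=1}^k\ell_{\bar v_i}\mod\mm^{k+1}.
\]
At the origin $y^+_{v_i}$ acts as $1$. There, Proposition \ref{Relations}(3) for $B=\{\bar v_i\}$ lets us replace $f^\sharp_{\{\bar v_i\}}$ by $-f^+_{\{v_i,\bar v_i\}}$. Hence
\[
\bL_{\nu^\sharp,J}(0)=(-1)^k\,\bL_{\nu,\Sigma}(0)=(-1)^kL^*.
\]
Combined with \eqref{opposite}, this is the required congruence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Take $J=\emptyset$ in Theorem \ref{Main} and restrict to $\kappa=1$. The left side becomes $\mathcal AL_p$. By \eqref{xi} and Proposition \ref{Hecke}(2), $\ell_v$ becomes $d\chi_v(q_v)=\rec_v(q_v)$. Since $\mathcal A(1)\ne0$, we may divide by $\mathcal A$.
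\end{proof}

\subsection{Some examples}\label{Examples}

Suppose that $\Pi$ is a twist of the Steinberg representation at a finite place. The monodromy operator there is regular nilpotent \cite{Ca}, so $V$ remains irreducible over every finite extension of $K$. In particular $V$ is not isomorphic to a non-trivial twist of itself, and so it is irreducible over every abelian extension. Thus (a) holds.

Now let $A/\Q$ be an elliptic curve with multiplicative reduction at $p$, and $q_A$ its Tate period. Let $K$ be an imaginary quadratic field over which this reduction is split. For $m\ge1$, take
\[
V=\big(\Sym^{2m-1}V_pA\big)(1-m)\big|_{G_K}.
\]
By \cite{NT} and base change, $V$ comes from a cuspidal $\Pi$ which is Steinberg above $p$. By \cite{Mok15}, $\Pi$ descends to a holomorphic $\pi$ on $\mathrm U(m,m)$, as in \cite[\S1.4]{DL}. The component $\pi_p$ is the Steinberg representation, so $\pi$ is ordinary with $\theta=1$.

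Let $\chi_0$ be any finite order character which is trivial at the places above $p$; it need not come from $\Q$. All these places are then exceptional, and $q_v=q_A\otimes\ord_v(q_A)^{-1}$.

\begin{coro}
In this situation the following hold for every $m\ge1$.
\begin{enumerate}
\item If $p=v\bar v$ splits and $\Gamma\cong\Z_p^2$, then $L_p\in\mathcal I^2$ and
\[
L_p\equiv\frac{\rec_v(q_A)\,\rec_{\bar v}(q_A)}{\ord_p(q_A)^2}\cdot\Ee^*\cdot\frac{L^{(Sp)}(V\otimes\chi_0,0)}{\Omega}\mod\mathcal I^3 .
\]
\item For any $p$, the order of $L_p(\langle\eps\rangle^s)$ at $s=0$ equals the number of places of $K$ above $p$ if and only if $L(V\otimes\chi_0,0)\ne0$.
\item Suppose that $p$ is inert, $\chi_0=1$ and $L(V,0)\ne0$. For all but finitely many finite order characters $\chi$ of the anticyclotomic $\Z_p$-extension, $L(V\otimes\chi,0)=0$ and $L_p(\chi\langle\eps\rangle^s)$ has a simple zero at $s=0$.
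\end{enumerate}
\end{coro}

\begin{proof}
Part (1) is Theorem \ref{ThmB}. So is part (2), because $\log_pq_A\ne0$ \cite{BDGP}.

For (3), take the two-variable function of Theorem \ref{ThmA}. Its cyclotomic derivative, restricted to the anticyclotomic line, is a bounded power series in one variable. By (2) it is non-zero at the trivial character, so it has finitely many zeros.

It remains to see that $L(V\otimes\chi,0)=0$ when $\chi$ is ramified at $p$. The twist by $\chi$ changes the root number at $p$ from $(-1)^{2m-1}=-1$ to $\epsilon(\frac12,\chi_p)^{2m}=1$. It does not change the contribution of any other prime: $\chi$ is trivial at the other non-split places, and at a split prime the two changes cancel. The root number of $V$ is $+1$, so that of $V\otimes\chi$ is $-1$.
\end{proof}

\end{document}
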